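\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\sH}{\mathsf H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\title{Scaling limit of the spin correlations for the critical $\varphi^4$ model on the square lattice}
\author{Claude}
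\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nearest-neighbour $\varphi^4$ model on $\Z^2$ at its critical point, for arbitrary coupling constants. We prove that its spin correlations, normalised by the two-point function, converge to the M\"obius covariant correlations of the critical Ising model. In particular $\eta=1/4$, and the two models have the same magnetisation field in the scaling limit. The proof is non-perturbative. We follow the model on a half-plane while the boundary is pushed outwards, and show that in the limit this motion obeys a closed Riccati equation.
\end{abstract}

\section{Introduction}

Fix $g>0$ and $\nu\in\R$, and set $U(s):=gs^2+\nu s$. For a finite set $\Lambda\subset\Z^2$ and $\beta>0$, the $\ph^4$ model on $\Lambda$ is given by
\[
\av{F}_{\Lambda,\beta}:=\frac1{Z_{\Lambda,\beta}}\int_{\R^\Lambda}F(\ph)\exp\Big(\beta\sum_{xy}\ph_x\ph_y-\sum_{x}U(\ph_x^2)\Big)\,\mathrm d\ph ,
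\]
where the first sum runs over the edges of $\Lambda$. Let $\beta_c\in(0,\infty)$ be the infimum of the values of $\beta$ with positive spontaneous magnetisation, and let $\av\cdot$ be the limit of $\av\cdot_{\Lambda,\beta_c}$ as $\Lambda\uparrow\Z^2$.

The universality hypothesis predicts that, at large distances, $\av\cdot$ cannot be distinguished from the critical Ising model. For the latter the answer is known. Identify $\R^2$ with $\mathbb C$, and let a spin indexed by a point of $\mathbb C$ be the spin at a nearest site. For distinct $a_1,\dots,a_{2n}$, set
\[
I(a_1,\dots,a_{2n}):=\Bigg(2^{-n}\sum_{\substack{\mu\in\{\pm1\}^{2n}\\ \mu_1+\dots+\mu_{2n}=0}}\ \prod_{i<j}|a_i-a_j|^{\mu_i\mu_j/2}\Bigg)^{1/2}.
\]
These functions are covariant under M\"obius maps, with scaling dimension $1/8$. The critical Ising model on $\Z^2$ satisfies \cite{Dub,CHI}
\begin{equation}\label{eq:ising}
\frac{\av{\sigma_{La_1}\cdots\sigma_{La_{2n}}}^{\mathsf{Ising}}}{\big(\av{\sigma_0\sigma_L}^{\mathsf{Ising}}\big)^n}\underset{L\to\infty}\longrightarrow I(a_1,\dots,a_{2n}).
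\end{equation}

The proofs of \eqref{eq:ising} rely on an exact solution, and none is known for $\ph^4$. The two models are nevertheless related: a $\ph^4$ spin is a limit of Ising models on complete graphs \cite{SG}. This leads to the tangled currents of \cite{GPPS22}. Krachun, Panagiotis and Panis \cite{KPP} described the tanglings through four-valent multigraphs, and showed that the resulting switching lemma moves from Wick's law to the Ising switching lemma as the couplings vary. Our main result says that in the plane only the Ising behaviour survives at large distances, whatever the couplings.

\begin{thm}\label{thm:main}
Let $g>0$, $\nu\in\R$ and $n\ge1$. Then, locally uniformly in the distinct points $a_1,\dots,a_{2n}\in\mathbb C$,
\[
\frac{\av{\ph_{La_1}\cdots\ph_{La_{2n}}}}{\av{\ph_0\ph_L}^{\,n}}\underset{L\to\infty}\longrightarrow I(a_1,\dots,a_{2n}).
\]
\end{thm}

\begin{rem}
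The theorem is unconditional. The continuity of the transition and the crossing estimates that we need are derived in Appendix~\ref{app}. We do not show that $L^{1/4}\av{\ph_0\ph_L}$ converges, only that it is slowly varying.
\end{rem}

To prove Theorem \ref{thm:main}, we place the spins below a horizontal $+$ boundary and push this boundary upwards. A ratio limit theorem (Proposition \ref{prop:ratio}) shows that, seen from afar, all local perturbations of the boundary are proportional. Pushing the boundary is therefore equivalent to inserting short $-$ intervals. The effect of such intervals is given by an asymptotic Pfaffian identity (Proposition \ref{prop:pf}), whose proof uses the multigraphs just mentioned. Together these facts give a closed evolution equation, in which the model enters only through a speed. The equation is singular when the boundary crosses a spin, but we show that it has only one solution compatible with our estimates. The same argument applies to the Ising model, so the two limits agree.

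Several ideas are borrowed. Asymptotic Pfaffian relations were discovered for finite-range Ising models by Aizenman, Duminil-Copin, Tassion and Warzel \cite{ADTW}. The duplicated system combines the variables of Percus and Lebowitz \cite{Leb} with cluster swapping \cite{She} and the absolute-value FKG inequality \cite{LO}. The ratio limit theorem follows the pattern of boundary Harnack principles \cite{BB} and uses Birkhoff's contraction \cite{Bir}. In conformal field theory, the motion of a boundary is generated by the stress tensor \cite{Car}. The spinors and determinants of Section \ref{sec:limit} are familiar from the exact solution \cite{Pal,CI,CHI}. The selection of scales in the appendix is in the spirit of \cite{ADC}.

By comparison, the universality theorems for bulk correlations that we know of require either integrability or a small parameter. They cover isoradial Ising models \cite{CIM} and the energy correlations of weak perturbations of the Ising model \cite{GGM}. A recent preprint \cite{OAI} treats spin correlations under weak perturbations. For the planar $\ph^4$ model, the critical behaviour and even the continuity of the transition are listed as open in \cite{GPPS25}.

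Theorem \ref{thm:main} determines the spin exponent and the limiting field.

\begin{cor}[The exponent $\eta$]\label{cor:eta}
For all $g>0$ and $\nu\in\R$, $\av{\ph_0\ph_x}=|x|^{-1/4+o(1)}$ as $|x|\to\infty$.
\end{cor}

\begin{cor}[Convergence of the magnetisation field]\label{cor:field}
The random variables
\[
L^{-2}\av{\ph_0\ph_L}^{-1/2}\sum_{x\in\Z^2}f(x/L)\,\ph_x,\qquad f\in C_c^\infty(\mathbb C),
\]
converge jointly in distribution to the critical Ising magnetisation field of \textup{\cite{CGN}}, normalised to have covariance $|x-y|^{-1/4}$.
\end{cor}

\subsubsection*{Notations}
We write $B_r(x):=x+[-r,r]^2$, and $\partial B_r(x)$ for its outermost layer of sites. We omit the centre when it is clear. The constants $c,C>0$ may depend on $g,\nu$ and on macroscopic parameters ranging in compact sets. We write $f\asymp f'$ if $cf'\le f\le Cf'$, $\osc f:=\sup f-\inf f$, and $\av{X;Y}$ for a covariance. From now on $\beta=\beta_c$.

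\section{The critical $\ph^4$ model and its duplicated system}\label{sec:tools}

A \emph{model} is a $\ph^4$ measure on a finite subgraph of $\Z^2$ with couplings $J_{xy}\in[0,\beta]$ and fields $h_x\in\R$. Infinite graphs are treated as limits. Some spins may be \emph{pinned} to given values. A \emph{ghost} is an additional $\pm1$ spin which multiplies a family of non-negative fields or pinned values.

By \cite{SG}, the standard inequalities for Ising ferromagnets apply; see \cite{FFS}. We use those of Griffiths, FKG, GHS and Simon--Lieb, the Gaussian bound on even correlations, the bound $|\av{\prod\ph_x}_h|\le\av{\prod\ph_x}_{|h|}$, and the Lee--Yang theorem. At $\beta_c$ the Simon--Lieb inequality gives
\begin{equation}\label{eq:SL}
\sum_{y\in\partial B_R}\av{\ph_0\ph_y}_{B_R}\ge c .
\end{equation}
We also use the inequalities of Ding, Song and Sun \cite{DSS}: for arbitrary fields $h$, and $h'\ge0$,
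\begin{equation}\label{eq:DSS}
\av{\ph_x}_{h+h'}-\av{\ph_x}_{h-h'}\le2\av{\ph_x}_{h'},\qquad \av{\ph_x;\ph_y}_h\le\av{\ph_x\ph_y}_0 .
\end{equation}

\paragraph{Random clusters.} Given $\ph$, open each edge independently with probability $1-\exp(-2J_{xy}(\ph_x\ph_y)_+)$, treating fields as edges to pinned spins. Call the result $\omega$. Given $(|\ph|,\omega)$, the clusters without pinned spins have independent uniform signs.

Suppose that fields and pinned values are non-negative. The law of $|\ph|$ is log-supermodular by Griffiths' inequality, and given $|\ph|$ the edges form an FK--Ising configuration. Hence the law $\Psi$ of $(|\ph|,\omega)$ is positively associated and increases with the couplings \cite{LO,GPPS25}. It decreases if a single-site weight is multiplied by a decreasing function of $|\ph_x|$. Conditionally on the outside of $\Lambda$, it dominates the free measure $\Psi^0_\Lambda$.

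\paragraph{The duplicated system.} Let $\ph,\ph'$ be independent copies of a model, and set
\[
u:=(\ph+\ph')/\sqrt2,\qquad v:=(\ph-\ph')/\sqrt2 .
\]
Construct $\omega_u$ and $\omega_v$ from $u$ and $v$ as above, and write $\bP$ for the joint law. Under $\bP$, the symbol $\lr$ refers to $\omega_v$. Flipping $v$ on a cluster exchanges the two copies there, and
\begin{equation}\label{eq:cov}
\av{\ph_x;\ph_y}=\bE[v_xv_y]=\bE\big[|v_xv_y|\,;\,x\lr y\big].
\end{equation}
The fields $u$ and $v$ interact only through the factors $e^{-3gu_x^2v_x^2}$. For non-negative fields and pinned values, the previous argument therefore shows that $(|v|,\omega_v,-|u|,-\omega_u)$ is positively associated and monotone in the boundary conditions.

For general signs, let $\bQ$ be the duplicated system in which all fields and pinned values are replaced by their absolute values. On moduli and edges, $\bP$ is $\bQ$ conditioned on the absence of an $\omega_u$-path between pinned spins of opposite signs. This event decreases in $\omega_u$. Consequently, for non-negative increasing functions $X,Y$ of $(|v|,\omega_v)$,
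\begin{equation}\label{eq:glue}
\bE[XY]\ge\bE[X]\;\bQ[Y].
\end{equation}

\paragraph{Large spins.} In all these measures, with or without conditioning on the edges, the conditional density at a site $x$ has three factors: the quartic weight, a monomial of bounded degree, and a function whose logarithm is $C(|h_x|+\sum_{y\sim x}|\ph_y|)$-Lipschitz. So for every $\eps>0$,
\begin{equation}\label{eq:mean}
\mathrm E\big[|\ph_x|\bigm|\text{rest}\big]\le C_\eps+\eps\Big(|h_x|+\sum_{y\sim x}|\ph_y|\Big).
\end{equation}
For bounded fields, the conditional mean of $e^{\ph_x^2}$ is likewise at most $C+\frac18\sum_{y\sim x}e^{\ph_y^2/2}$. If the pinned values are bounded by $M$ and lie at distance at least $d$ from $x$, iteration gives
\begin{equation}\label{eq:mom}
\mathrm E\big[e^{\ph_x^2}\bigm|\text{edges}\big]\le C+2^{-d}e^{M^2/2}.
\end{equation}
In the duplicated system, read $|(\ph_x,\ph'_x)|$ for $|\ph_x|$. We call values \emph{tame} at scale $r$ if they are bounded by $r^{1/3}$. In a region of polynomial size, untame values have probability smaller than any power of $r$. Such errors are called \emph{negligible}. Scales are always assumed large.

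The next lemma shows that a fixed boundary value already acts as a maximal one.

\begin{lem}[Pinning]\label{lem:pin}
There exist $b>0$ and $p<1$ with the following property. Consider a model with non-negative fields and pinned values, a set $S$ of sites, and a site or ghost $o\notin S$. Assume that the fields are at most $2\beta b$ and the pinned values at most $b$, except for values tame at scale $r$ lying at distance at least $r/100$ from $S$. If $(\epsilon_x)_{x\in S}$ are independent Bernoulli$(p)$ variables, then
\[
\av{\ph_o}\le\mathrm E\,\av{\ph_o\mid\ph|_S=b\epsilon}\le\av{\ph_o\mid\ph|_S=b}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:mean}, we can fix $b$ so that $\av{|\ph_x|}\le b/2$ for all $x\in S$ in all such models. The event $\ph_x>0$ then has probability at most some $p\in[\frac12,1)$. The function $f(s)=\av{\ph_o\mid\ph_x=s}$ is increasing by FKG, and concave on $\R_+$ by GHS. Jensen's inequality gives $\av{\ph_o}\le\av{f((\ph_x)_+)}\le(1-p)f(0)+pf(b)$. The two pinned models again satisfy the assumptions, so we can proceed site by site.
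\end{proof}

Let $m(R)$ be the mean of $\ph_0$ in zero field when $\partial B_R$ is pinned to $b$. By Lemma \ref{lem:pin}, $m$ is non-increasing, and
\begin{equation}\label{eq:m}
\big|\av{\ph_0\mid\ph|_{\partial B_{2R}}}\big|\le m(R)\quad\text{for tame boundary values.}
\end{equation}
With \eqref{eq:SL}, this gives $m(R)\ge c/R$. The following estimates are proved in Appendix \ref{app}.

\begin{thm}[Mixing and crossings]\label{thm:mix}
\leavevmode
\begin{enumerate}
\item[$(i)$] Let $S\subset B_r$, and let $S'$ be at distance $R\ge\eps r$ from $S$. Let $Z(\eta,\zeta)$ be the partition function of a model with arbitrary fields, with $S$ pinned to $\eta$ and $S'$ to $\zeta$. For values tame at scale $r$,
\[
\Big|\log\frac{Z(\eta,\zeta)Z(\eta',\zeta')}{Z(\eta,\zeta')Z(\eta',\zeta)}\Big|\le C_\eps\,(r/R)^c .
\]
\item[$(ii)$] Consider a $3r\times r$ rectangle whose $r$-neighbourhood has couplings $\beta$ and no field. Conditionally on tame values outside this neighbourhood, open and dual crossings in the long direction each have probability at least $c$.
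\item[$(iii)$] For $r\le R\le r^{5/4}$, one has $m(r)\le C(R/r)^{1/2}m(R)$.
\end{enumerate}
\end{thm}

We refer to $(i)$ as \emph{mixing}. It bounds the density of the law in one region when the conditions in a distant region are changed. It extends to $\omega$, $\omega_u$ and $\omega_v$, since the edges are independent given the spins.

\begin{lem}\label{lem:v}
The open crossing estimate of Theorem \ref{thm:mix}$(ii)$ holds for $\omega_v$. Moreover, if the field is bounded and has constant sign in $B_{2R}\setminus B_{r/2}$, then $\bP[B_r\lr\partial B_R]\le C(r/R)^c$, also conditionally on tame values outside this annulus.
\end{lem}

\begin{proof}
By mixing, we may choose the model outside the region concerned. For the first claim take $\Z^2$ in zero field, and let $q(r)=\bP[B_r\lr\partial B_{2r}]$. Mixing gives $q(100r)\le Cq(r)^2$ up to a negligible error. If $q(r)$ were small for one large $r$, then $q(100^kr)$ would decay faster than any power of the scale, contradicting \eqref{eq:SL} and \eqref{eq:cov}. So short crossings have probability at least $c$. The theorem of K\"ohler-Schindler and Tassion, recalled in Appendix \ref{app}, gives long crossings.

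For the second claim we may assume that $R\le r^2$ and that the field is non-negative. Let $M=r^{1/3}$. Up to a negligible error, the probability increases if we pin $\ph=M$ and $\ph'=-M$ on $\partial B_r\cup\partial B_R$. Flip $v$ on the cluster of $\partial B_r$. This shows that the probability of no connection is $Z(-M,M)Z(M,-M)/\big(Z(M,M)Z(-M,-M)\big)$, and mixing concludes.
\end{proof}

\section{The model on the half-plane}\label{sec:half}

Let $\theta(s):=\min(1,s_+)$. For $t\in\R$ and $\xi:\Z\to\{\pm1\}$, define a measure $\av\cdot_t^\xi$ as follows. An edge whose lower endpoint has height $j$ has coupling $\beta\theta(t-j)$. The site $(x,j)$ has field $2\beta b\,\xi(x)\,\theta(j-t+3)$.

Put $T=\lfloor t\rfloor$. The sites above row $T+1$ are isolated, and we discard them. Those of row $T+1$ are \emph{leaves}. Every other site has a full coupling to the site below it. The field is supported on rows $T-2,\dots,T+1$. The function $\xi$ will have at most four sign changes, called \emph{jumps}. To move a jump by one unit, we vary one value of $\xi$ continuously in $[-1,1]$. If $\xi=1$ outside a finite set, the ratio of partition functions $Z^\xi/Z^+$ is well defined. For $T<t<T+1$, the $t$-derivative of the logarithm of the weight is $\sum_xD_x$, where
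\[
D_x:=\beta\ph_{x,T}\big(\ph_{x,T+1}+\tfrac12\ph_{x-1,T}+\tfrac12\ph_{x+1,T}\big)-2\beta b\,\xi(x)\,\ph_{x,T-2}.
\]

Let $L$ be large, $M:=\log L$ and $r_0:=M^7$. We may condition all spins in $B_{L^2}$ to lie in $[-M,M]$. By \eqref{eq:mom}, this changes probabilities and moments by less than any power of $L$, for all pinned values in $[-M,M]$. It preserves FKG, \eqref{eq:glue} and mixing, and it makes every configuration tame at scales above $M^3$. Suprema over boundary values refer to this truncated model. For quantities of polynomial size we pass freely between the two models. For a function $f$ of the spins in $B_R$, write
\[
f_R:=\av{f\mid\ph|_{\partial B_R}}.
\]

\subsection{A ratio limit theorem}

We first show that an $\omega_v$-path can leave the boundary at bounded cost.

\begin{lem}\label{lem:leave}
Let $r\ge r_0$ and $S\subset B_{r+1}$, where the boxes have any common centre in the half-plane. Let $W=1$, or $W=|v_y|$ with $y\in S$. Let $\square$ be the box of radius $r/10$ at distance $5r/2$ straight below the centre. Then
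\[
\bE[W;\,S\lr\partial B_{2r}]\le C\,\bE[W;\,S\lr\square\text{ in }B_{3r}].
\]
This remains true if spins in $B_r$ or outside $B_{4r}$ are pinned, to the same values in both copies. The analogous bound holds for paths going inwards.
\end{lem}

\begin{proof}
Choose $s\in[1.5r,1.9r]$ such that no jump lies between the radii $s$ and $s+r/10$. Put $s_k=s+2^{-k/2}r/10$, $d=2^{-k}r$ and $n_k=\bE[W;S\lr\partial B_{s_k}]$. Let $N$ be the expectation on the right-hand side. Consider a path from $S$ to $\partial B_{s_k}$, between the radii $s_{k+1}$ and $s_k$.

If it reaches depth $d$ below the boundary, it meets one of $C4^k$ boxes of radius $d/10$ centred at depth at least $d$. By Lemma \ref{lem:v}, a circuit around this box connected to $\square$ has $\bQ$-probability at least $c2^{-Ck}$, and we apply \eqref{eq:glue}.

Otherwise the path follows the boundary. It then crosses $c2^{k/2}$ consecutive disjoint annuli outside $B_{s_{k+1}}$, of inner radius of order $d$ and large fixed aspect ratio. There are $C2^k$ possible positions, and each annulus is crossed with conditional probability at most $\frac12$. Therefore, as long as $d\ge\sqrt r$,
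\[
n_k\le C2^{Ck}N+C2^k\exp(-c2^{k/2})\,n_{k+1}.
\]
Finally, any site of $\partial B_{s_k}$ other than a leaf is connected to $\square$ with $\bQ$-probability at least $r^{-C}$. So $n_k\le r^CN$ for all $k$, and iteration gives $n_0\le CN$. The proof for inward paths is the same.
\end{proof}

Set $\pi_x(r,R):=\bP[B_r(x)\lr\partial B_R(x)]$ and $\pi_x(R):=\pi_x(10,R)$. Two arms in separated regions are independent up to constants, by mixing. By Lemma \ref{lem:leave} we may require them to end in boxes away from the boundary, and \eqref{eq:glue} then joins them at bounded cost. A weight $|v_x|$ changes an arm probability by a bounded factor, by \eqref{eq:glue} and \eqref{eq:mom}. We obtain, for $s\ge r_0$ and sites $x,y$ which are not leaves,
\begin{gather}
\pi(r,R)\asymp\pi(r,s)\,\pi(s,R),\qquad\pi(s,2s)\ge c,\label{eq:qm}\\
\av{\ph_x;\ph_y}\asymp\pi_x(R)\,\pi_y(R),\qquad R=|x-y|.\label{eq:two}
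\end{gather}
The upper bound in \eqref{eq:two} also holds for leaves. Now pin $\partial B_r$ to $\eta$ and $\partial B_{20r}$ to $\zeta$, and let $y,z$ be sites of the annulus coupled to its inner and outer boundary respectively. The same argument gives functions $n,n'$ such that, uniformly in $\eta$ and $\zeta$,
\begin{equation}\label{eq:harnack}
\av{\ph_y;\ph_z}^{\eta,\zeta}\asymp n(y,\eta)\,n'(z,\zeta).
\end{equation}

Next, give the two copies different values on $\partial B_R$, and exchange them on the clusters of $B_r$ when these do not reach $\partial B_{R/2}$. For $f$ supported in $B_r$, and for a fixed polynomial $D$ of the spins in $B_{10}$, this gives the first two bounds in
\begin{equation}\label{eq:osc}
\osc f_R\le C\pi(r,R)\osc f,\qquad\osc D_R\le C\pi(R),\qquad\osc(\ph_x)_R\ge c\,\pi_x(R).
\end{equation}
In the third bound $x$ is not a leaf. It follows from the second and \eqref{eq:two}, since $\av{\ph_x;\ph_y}\le\osc(\ph_x)_R\osc(\ph_y)_R$ when $|x-y|=4R$.

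\begin{prop}[Ratio limit theorem]\label{prop:ratio}
Let $r_0\le r\le R/2$. There is an increasing function $k$ of the spins on $\partial B_R$ such that, for every $f$ supported in $B_r$ and some $\lambda=\lambda(f)\in\R$,
\[
\osc(f_R-\lambda k)\le C(r/R)^c\,\pi(r,R)\osc f .
\]
Suppose that $f$ and the model in $B_R$ are invariant under a symmetry $\Theta$ of the box composed with $\ph\mapsto-\ph$. Then one can take $\lambda=0$.
\end{prop}

\begin{proof}
Let $X_j$ be the spins on $\partial B_{20^jr}$, and $Pf(\zeta)=\av{f(X_j)\mid X_{j+1}=\zeta}$. Write $f\preceq f'$ if $f'-f$ is increasing. Let $Z(\eta,\zeta)$ be the partition function of the annulus between the two layers, and put
\[
\Phi_{x,\zeta}(\eta)=\partial_{\zeta_x}\log Z(\eta,\zeta),\qquad\Lambda(\zeta)=\log\frac{Z(M,\zeta)}{Z(-M,\zeta)} .
\]
Then $\partial_{\zeta_x}Pf=\Cov_\zeta(\Phi_{x,\zeta},f)$. The function $\Phi_{x,\zeta}$ is increasing, with oscillation $o_x:=\partial_{\zeta_x}\Lambda$. By mixing, $\osc\Lambda\le C$. By \eqref{eq:harnack}, the gradients of all the functions $\Phi_{x,\zeta}$ are proportional up to bounded factors. So there is one increasing function $e$, with $\osc e=1$, such that
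\[
c\,o_xe\preceq\Phi_{x,\zeta}\preceq C\,o_xe .
\]

Let $f$ be increasing and $\sigma(\zeta)=\Cov_\zeta(e,f)$. By FKG, $\partial_{\zeta_x}Pf\asymp o_x\sigma$. Moreover $\partial_{\zeta_x}\sigma=\Cov_\zeta(\bar\Phi_{x,\zeta}\bar e,f)$, where bars denote centring. Since $\pm\bar\Phi_{x,\zeta}\bar e\preceq Co_xe$, we get $|\partial_{\zeta_x}\sigma|\le Co_x\sigma$. Integrating along a monotone path from $\zeta\equiv-M$ shows that $\sigma\asymp\sigma(-M)$. Thus
\[
c\,\sigma(-M)\Lambda\preceq Pf\preceq C\,\sigma(-M)\Lambda .
\]
So $P$ maps the cone of increasing functions modulo constants into a set of bounded projective diameter. By Birkhoff's theorem \cite{Bir}, it contracts the projective metric by a fixed factor. After $n$ steps, the image of any increasing function therefore lies between $(1\pm Ce^{-cn})\lambda k$ for the order $\preceq$, with a common $k$. With \eqref{eq:osc}, this proves the claim for increasing $f$.

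For general $f$ we have $|\partial_{\zeta_x}Pf|\le o_x\osc f$. Hence $Pf$ is the difference of the increasing functions $Pf+\Lambda\osc f$ and $\Lambda\osc f$, and the claim follows.

In the symmetric case, let $\tilde k(\ph)=k(-\ph\circ\Theta)$. The estimate also holds with $\tilde k$ in place of $k$. Since $\tilde k$ is decreasing, $\osc(k-\tilde k)=2\osc k$. So $|\lambda|\osc k$ is itself bounded by the error term.
\end{proof}

\subsection{Moving the boundary}

Let $\pi^{\rm bulk}$, $\pi^{\rm flat}$ and $\pi^{\rm jump}$ be the arm probabilities in the full plane, at a boundary with constant $\xi$, and at the jump of a boundary with a single jump. By mixing and \eqref{eq:qm}, every arm probability below is comparable to a product of these. By \eqref{eq:mom}, changing $\xi$ at one column changes them by a bounded factor.

\begin{lem}[Arm exponents]\label{lem:arms}
Uniformly in $t$,
\[
\pi^{\rm bulk}(R)\asymp m(R),\qquad\pi^{\rm flat}(R)\asymp R^{-2},\qquad\pi^{\rm jump}(R)\asymp R^{-1}.
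\]
\end{lem}

\begin{proof}
The first estimate follows from \eqref{eq:m} and \eqref{eq:osc}. With Lemma \ref{lem:v} it gives $m(KR)\le CK^{-c}m(R)$.

Let $\mu(k)$ be the magnetisation at distance $k$ below a row pinned to $b$. By Lemma \ref{lem:pin}, $\mu(k)\le m(k)$. By GHS the magnetisation is subadditive in non-negative fields, so $m(k)\le4\mu(k)$. Let $a=(0,T-k)$. Then $\av{\ph_a}_t^+\le\mu(k-3)$ by Lemma \ref{lem:pin}. By Griffiths' inequality, the magnetisation at $a$ is at least $\mu(k)$ after halving all fields, and at least $\mu(k-4)$ after adding a field $\beta b$ on row $T-5$. Concavity in these two directions gives
\[
\sum_x\av{\ph_{x,T-1};\ph_a}^+_t\le C\big(\mu(k-3)-\mu(k)\big),\qquad
\sum_x\av{\ph_{x,T-5};\ph_a}^+_t\ge c\big(\mu(k-4)-\mu(k-3)\big).
\]
Sum the first inequality over $R\le k\le2R$ and use \eqref{eq:two}. This gives $R^2\pi^{\rm flat}(R)\le C$. Sum the second over $R\le k\le KR$, with $K$ so large that the right-hand sides add up to at least $c\,m(R)$. By the bound just proved, the terms with $|x|>K'R$ contribute at most $CKm(R)/K'$. Taking $K'$ large gives $R^2\pi^{\rm flat}(R)\ge c$.

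Finally take $k=R$, and move a single jump from $-KR$ to $KR$. For large fixed $K$, mixing shows that $\av{\ph_a}$ changes by an amount of order $m(R)$. By \eqref{eq:two}, each unit step contributes an amount of order $\pi^{\rm jump}(R)\,m(R)$, always with the same sign.
\end{proof}

We record three consequences. Write $Z^I$ for $Z^\xi$ when $\xi=-1$ exactly on $I$, and let $z(n)=\log(Z^{[1,n]}/Z^+)$. Mixed differences of $\log Z^\xi$ in the positions of two jumps are integrals of covariances of spins at these jumps. Hence, for $r_0\le r\le R/2$,
\begin{equation}\label{eq:Z}
z(n+1)-2z(n)+z(n-1)\asymp n^{-2},\qquad
\log\frac{Z^{[0,r]\cup[R,2R]}\,Z^+}{Z^{[0,r]}\,Z^{[R,2R]}}\asymp\Big(\frac rR\Big)^2 .
\end{equation}
The upper bound in the second estimate uses \eqref{eq:osc}. Also $z(n+1)-z(n)\to0$, by mixing and the symmetry of a single jump.

Lastly, let $|x-x'|\le r$ with $r_0\le r\le R/10$, and let $B_R$ be a box away from the boundary centred at $(x+x')/2$. Proposition \ref{prop:ratio}, with the reflection through this centre, gives
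\begin{equation}\label{eq:cont}
|(\ph_x-\ph_{x'})_R|\le C(r/R)^c\,m(R).
\end{equation}

Fix a small $\eps>0$. Where $\xi$ is constant, let $\cF_x$ be the factor by which the weight is multiplied when $\xi$ is reversed on $[x,x+\eps L]$. We normalise it to have mean $1$ when $\xi$ is constant everywhere.

\begin{lem}\label{lem:push}
For $L$ large, there are constants $\kappa_t$, $1$-periodic in $t$ and bounded by $C(\eps L)^{-2}$, such that the following hold.
\begin{enumerate}
\item[$(i)$] If $R\ge\sqrt\eps L$ and $\xi$ is constant in the box $B_R$ centred at $(x,T)$, then
\[
\osc(D_x-\kappa_t\cF_x)_R\le C\eps^cR^{-2}.
\]
\item[$(ii)$] If $B_R$ is centred at a jump $x_0$ and contains no other, and $\sqrt L\le r\le R/10$, then
\[
\osc\Big(\sum_{|x-x_0|\le r}D_x\Big)_R\le C(r/R)^cR^{-1}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ By symmetry we may take $\xi=1$. Let $r=2\eps L$, and first let $R=\sqrt\eps L$. We have $\osc(D_x)_r\le Cr^{-2}$, and $(\cF_x)_r\asymp1$ by mixing. Growing the reversed interval column by column writes $\log(\cF_x)_R$ as a sum of decreasing functions. By \eqref{eq:osc}, at least $r/4$ of them have oscillation at least $c\,r^{-1}(r/R)^2$. Thus $\osc(\cF_x)_R\ge c(r/R)^2$. Apply Proposition \ref{prop:ratio} to $(D_x)_r$ and $(\cF_x)_r$, and let $\kappa_t$ be the ratio of the two coefficients. This proves the claim for $R=\sqrt\eps L$, and \eqref{eq:osc} extends it to larger $R$.

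$(ii)$ Let $f$ be the sum of the $D_x$ with $s/2<|x-x_0|\le s$, where $s\ge r_0$. By Lemma \ref{lem:arms}, $\osc f_{2s}\le C/s$. The function $f$ is invariant under the reflection at the jump composed with $\ph\mapsto-\ph$. Proposition \ref{prop:ratio} gives $\osc f_R\le Cs^{-1}(s/R)^{1+c}$. In the same way, the terms with $|x-x_0|\le r_0$ contribute at most $Cr_0(r_0/R)^{1+c}$. Sum over $s=r,r/2,\dots$
\end{proof}

\subsection{The Pfaffian relation}

We now use macroscopic coordinates. Let $A$ be a finite subset of $\{\operatorname{Im}z<t\}$, and put $\ph_A:=\prod_{a\in A}\ph_{La}$. For $k\in\{0,2,4\}$ and $x_1<\dots<x_k$, let $\xi$ equal $1$ at infinity and jump at the points $Lx_i$. With the boundary at height $Lt$, set
\[
Y^A_t(x_1,\dots,x_k):=\frac{Z^\xi/Z^+}{(Z^{[0,L]}/Z^+)^{k/2}}\cdot\frac{\av{\ph_A}^\xi_{Lt}}{m(L)^{|A|}} .
\]
These functions are locally bounded, by \eqref{eq:m}, \eqref{eq:Z} and mixing. They are asymptotically equicontinuous in $A$, by \eqref{eq:cont}.

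\begin{prop}\label{prop:pf}
Write $Y_{ij}$ for $Y^A_t(x_i,x_j)$, and similarly $Y_\emptyset$ and $Y_{1234}$. Then, locally uniformly in $t$, $A$ and $x_1<\dots<x_4$,
\[
Y_\emptyset Y_{1234}-Y_{12}Y_{34}+Y_{13}Y_{24}-Y_{14}Y_{23}\underset{L\to\infty}\longrightarrow0 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a crossing.} Fix a small $\delta>0$. Remove the field within distance $\delta L$ of each $Lx_i$, and restrict the model to $B_{L/\delta}$ with free boundary conditions. Number the three bounded arcs $2,3,4$ from left to right, and call the remainder arc $1$. Let the sign of the field on arc $i$ be a ghost $\ph_i$.

By mixing, removing the field near $Lx_i$ multiplies the weight by a constant, up to a relative error $O(\delta^c)$. This constant depends only on whether $\xi$ jumps at $Lx_i$. In each product in the statement, exactly one factor has a jump there, so these constants are common to the four products. The same holds for the restriction to $B_{L/\delta}$. Also by mixing, each of the sixteen values of the ghosts has probability at least $c_\delta$.

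In the duplicated system, $u_1v_2u_3v_4$ equals $4\ph_1\ph_2\ph_3\ph_4$ if $(\ph'_1,\dots,\ph'_4)=(\ph_1,-\ph_2,\ph_3,-\ph_4)$, and vanishes otherwise. Summing over the ghosts gives exactly the four products in the statement, with their signs. It therefore suffices to show that, for fixed $\delta$,
\[
\bE[u_1v_2u_3v_4\,\Sigma]=o\big(m(L)^{2|A|}\big).
\]
Here $\Sigma$ is the average of $\ph_A\ph'_A$ as each point of $A$ ranges over a small fixed box. The averaging is removed afterwards by \eqref{eq:cont}.

Since $\ph_x\ph'_x=(u_x^2-v_x^2)/2$, the variable $\Sigma$ depends only on the moduli. Iterating Theorem \ref{thm:mix}$(iii)$ gives $m(r)\le(\log L)^C(L/r)^{1/2}m(L)$ for $r\le L$. By \eqref{eq:m},
\[
\bE[\Sigma^2]\le C\Big(L^{-2}\sum_{|y|\le L}m(1+|y|)^4\Big)^{|A|}\le(\log L)^Cm(L)^{4|A|}.
\]
Given moduli and edges, the mean of $u_1v_2u_3v_4$ is four times an indicator. By the Cauchy--Schwarz inequality, it is enough to prove
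\begin{equation}\label{eq:nocross}
\bE[u_1v_2u_3v_4]\le CL^{-c}.
\end{equation}

\emph{Step 2: a bad event.} Let $\mathcal B$ be the event that one of the following occurs. Paths use lattice edges only.
\begin{itemize}
\item An $\omega_v$-path of diameter at least $\delta L$ comes within $10\sqrt L$ of arc $1$ or $3$, or the same happens for $\omega_u$ and arc $2$ or $4$.
\item There is a site $z$ at distance at least $10\sqrt L$ from the arcs with the following property. For at least half of the scales $r=10^j\in[L^{1/4},L^{1/2}]$, the annulus $B_{2r}(z)\setminus B_r(z)$ is crossed by an $\omega_u$- or $\omega_v$-path staying within $\eta r$ of the boundary of the domain.
\end{itemize}
If $u_1u_3\ne0$, the two copies have the same field on arcs $1$ and $3$. Cover these arcs by boxes of size $\sqrt L$. Use Lemma \ref{lem:arms} at distance more than $L^{3/4}$ from their ends, and Lemma \ref{lem:v} near the ends. Arcs $2$ and $4$ are symmetric under $\ph'\mapsto-\ph'$. In the second case, each annulus is crossed with conditional probability at most $Ce^{-c/\eta}$, so a union bound over $z$ applies if $\eta$ is small. Hence
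\begin{equation}\label{eq:bad}
\bE\big[|u_1v_2u_3v_4|\,;\,\mathcal B\big]\le CL^{-c}.
\end{equation}

\emph{Step 3: diagrams.} At fixed $L$, approximate each ghost by a spin with potential $g'(s^2-1)^2$, where $g'\to\infty$. All spins are then of $\ph^4$ type. Put $\Phi=(\ph,\ph')$. Since
\[
\ph^4+\ph'^4=\tfrac32|\Phi|^4-(u^4+v^4),
\]
the single-site law of $\Phi$ is $e^{g(u^4+v^4)}$ times a rotation invariant measure. Expand this exponential and the factors $e^{J_{xy}\Phi_x\cdot\Phi_y}$. Under a rotation invariant measure, the integral of $\prod_i(e_i\cdot\Phi)$ is a positive multiple of the sum over pairings of $\prod(e_i\cdot e_j)$. We obtain a sum over diagrams made of lattice steps, four-valent vertices and sources, whose half-edges are paired at each site. The picture at one site corresponds to the backbone multigraphs of \cite{KPP}.

In the basis $(u,v)$, each connected component of a diagram carries a single letter. A diagram with $k$ components has contraction $2^{k-2}$ for $\ph_1\ph_2\ph_3\ph_4$. For $u_1v_2u_3v_4$ it has contraction $2^{k-2}\mathbf 1_{\mathcal X}$, where $\mathcal X$ is the event that the sources $1,3$ lie in one component and $2,4$ in another. Thus, for a probability $\mathbb P$ on diagrams,
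\[
\bE[u_1v_2u_3v_4]=\av{\ph_1\ph_2\ph_3\ph_4}\;\mathbb P[\mathcal X].
\]
Given the moduli, the steps carrying $u$ and those carrying $v$ are Ising random currents. They can be coupled to lie inside $\omega_u$ and $\omega_v$ conditioned to connect their sources \cite{LW,ADTW}. So the diagrams of $\mathcal X$ whose source components realise $\mathcal B$ contribute at most \eqref{eq:bad}.

We now describe $\mathbb P$ in the basis $(\ph,\ph')$. There a vertex equals $\frac g2\ph^2\cdot\ph^2+3g\,\ph^2\cdot\ph'^2+\frac g2\ph'^2\cdot\ph'^2$, and we regard it as a \emph{link} between two strands. Give a length to each pair of half-edges through the identity
\[
\int\ph^{2k}f(\ph^2)\,\mathrm d\ph=(2k-1)!!\int\!\!\int_{\R_+^k}f\Big(\ph^2+2\sum_i\tau_i\Big)\,\mathrm d\tau\,\mathrm d\ph .
\]
Inserting a factor $\ph^2$ in a visit of length $\tau$ gives a factor $2\tau$. Strands that never leave the site are absorbed in the variable $\ph$ by the same identity. Summing over the links therefore restores the product measure. We obtain the following description.
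\begin{itemize}
\item The strands of the two copies are independent, and form the random walk representations of \cite{BFS}. The first copy has two walks $\mathsf p,\mathsf p'$ pairing the sources, and loops. The second has only loops.
\item Given the strands, two visits to one site, of lengths $\tau$ and $\tau'$, are linked with probability at least $1-e^{-4g\tau\tau'}$, independently for different pairs.
\end{itemize}
Let $Z(\tau)$ be the partition function with potentials $U(\ph_x^2+2\tau_x)$. Given the trajectories of the walks, the lengths of their visits have density proportional to $Z(\tau)$, where $\tau_x$ is the total length at $x$. The intensity of a single loop has the same form. Under its Palm measure, the other loops are those of the model with the shifted potentials. This model is dominated by the original one, so at the sites used below
\begin{equation}\label{eq:lengths}
|\partial_{\tau_x}\log Z(\tau)|\le C(1+\tau_x).
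\end{equation}

\emph{Step 4: linking the walks.} Condition on trajectories $\mathsf p$ from $1$ to $3$ and $\mathsf p'$ from $2$ to $4$ which do not realise $\mathcal B$. They contain lattice paths joining the corresponding arcs, each far from the two other arcs. By planarity these paths meet at a site $z$, which is far from all arcs. There are $c\log L$ scales $r=10^j$ at which both paths have a point in $B_{2r}(z)\setminus B_r(z)$ at distance at least $\eta r$ from the boundary. Consider the corresponding disjoint annuli $B_{3r}(z)\setminus B_{r/2}(z)$.

Suppose first that the walks share a site of such an annulus, and visit it $n$ and $n'$ times. Let $\tau,\tau'$ be their total lengths there, and $k=n+n'$. Given the lengths elsewhere, $s=\tau+\tau'$ has density proportional to $s^{k-1}Z(s)$, and $\tau/s$ is an independent Beta$(n,n')$ variable. Comparing $s$ with $2s$ by \eqref{eq:lengths} shows that $s\ge c\sqrt k$ with probability at least $\frac12$. Also $\tau\tau'/s^2\ge c/k$ with probability at least $\frac12$. So the walks are linked at this site with conditional probability at least $c$.

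In each of the other annuli, join the two points by a curve away from the boundary. Surround it by four nested disjoint tubes of width $c\eta r$. We use the random cluster configuration of the second copy. It contains the loops, and the edges that they use an odd number of times form a uniform even subgraph of it \cite{LW,GJ}. By Theorem \ref{thm:mix}$(ii)$, each outermost tube contains a dual circuit with conditional probability at least $c$. Explore the clusters and their moduli from outside the tubes. The regions left inside these circuits carry independent models, whose single-site weights are modified only on their boundary.

In such a region, let $\mathcal L$ be the set of loops that surround the curve and stay in the annular domain spanned by the three inner tubes. With probability at least $c$, these tubes contain a dual, an open and a dual circuit. The even subgraph then winds an odd number of times between the dual circuits with probability $\frac12$. So $\mathcal L$ has intensity at least $c$.

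Each loop of $\mathcal L$ meets both walks. Select an intersection site with each walk, using only the trajectories. By \eqref{eq:lengths}, a fixed fraction of the intensity comes from loops with length at least $1$ at both sites. Under the Palm measure, a dual path across the tubes excludes all other loops of $\mathcal L$, and it has probability at least $c$. Hence such a loop is present with probability at least $c$. By \eqref{eq:lengths} again, each walk has length at least $1$ at its selected site with conditional probability at least $c$. The loop is then linked to both walks with probability at least $c$.

Reveal the second copy, then the lengths of the walks, then the links. The above bounds show that the walks remain in different components with probability at most $Ce^{-c\log L}$. This proves \eqref{eq:nocross}.
\end{proof}

\begin{rem}\label{rem:ising}
Everything above, and Appendix \ref{app}, applies to the critical Ising model. Pinning a site to a real value then means replacing it by the corresponding field on its neighbours. Steps 3 and 4 are not needed: since $u_xv_x=0$, an $\omega_u$-path cannot meet an $\omega_v$-path, so \eqref{eq:nocross} follows from \eqref{eq:bad}.
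\end{rem}

\section{Scaling limit of the spin correlations}\label{sec:limit}

Theorem \ref{thm:main} will follow from a comparison on the half-plane. A tilde marks quantities for the Ising model.

\begin{prop}\label{prop:main}
Every sequence $L\to\infty$ has a subsequence along which
\[
C_t(A):=\lim m(L)^{-|A|}\av{\ph_A}^+_{Lt}
\]
and its Ising analogue $\tilde C_t(A)$ exist, locally uniformly. Moreover, there are $\lambda,\alpha>0$ such that $C_t(A)=\lambda^{|A|}\tilde C_{\alpha t}(A_\alpha)$ for all $t$ and $A$, where $A_\alpha$ is the image of $A$ under $x+iy\mapsto x+i\alpha y$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By mixing and \eqref{eq:m}, $|\av{\ph_A}^+_{Lt}-\av{\ph_A}|\le Ct^{-c}m(L)^{|A|}$ for large $t$, and likewise for the Ising model. Let $t\to\infty$ in Proposition \ref{prop:main}. By \eqref{eq:ising}, along the subsequence, $m(L)^{-2n}\av{\ph_A}$ converges to $\lambda_1^{2n}I(A_\alpha)$ for $|A|=2n$. Here $\lambda_1>0$, because $\av{\ph_0\ph_L}\asymp m(L)^2$ by \eqref{eq:two}. The two-point function is invariant under the exchange of the axes, so $\alpha=1$. The normalised limit is therefore $I$, whatever the subsequence. The convergence is locally uniform by \eqref{eq:cont}.
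\end{proof}

The rest of the section proves Proposition \ref{prop:main}.

\subsection{The evolution equation}

Let $\av\cdot^{x,y}_{Lt}$ be the measure with $\xi=-1$ exactly between $Lx$ and $Ly$.

\begin{lem}\label{lem:reg}
Along a subsequence, the limits
\[
C_t(A)>0,\qquad\gamma(x):=\lim Y^\emptyset_t(0,x),\qquad w_t^A(x,y):=\lim\frac{\av{\ph_A}_{Lt}^{x,y}}{\av{\ph_A}^+_{Lt}}
\]
exist locally uniformly, and have the following properties.
\begin{enumerate}
\item[$(i)$] The function $\gamma$ does not depend on $t$, is decreasing on $(0,\infty)$, and $\gamma(x)\asymp1/x$.
\item[$(ii)$] Let $d(y)$ be the distance from $y+it$ to $A$. Then $|w|\le1$, $w(x,x)=1$, and
\[
|\partial_yw(x,y)|\le\frac C{d(y)}\min\Big(1,\frac{|x-y|}{d(y)}\Big).
\]
For fixed $A$, the constant is uniform over bounded $t$ above $A$.
\item[$(iii)$] Let $A=A'\cup\{0\}$, with $A'$ strictly below the real axis. As $s\downarrow0$,
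\[
C_s(A)=(1+O(s))\,C_s(A')\,C_s(\{0\})=O(s^{-1/2}).
\]
Moreover, there is a function $\psi=\psi_s$ with $|\psi(x)-\sgn x|\le C\min(1,s/|x|)$ such that
\[
\Delta(x,y):=w_s^A(x,y)-\psi(x)\sgn(y)\,w_s^{A'}(x,y)=O\big(\min(1,s+s/|y|)\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Around each point of $A$, take a box whose radius is a tenth of the distance to the boundary and to the other points. Replace $\ph_A$ by its conditional mean given the spins outside these boxes. By \eqref{eq:m}, Griffiths' inequality and the bound $m\le4\mu$ in the proof of Lemma \ref{lem:arms}, this mean is at most $C\av{\ph_A}^+$ in absolute value. Covariances with $\ph_A$ can therefore be bounded by \eqref{eq:osc}.

A unit move of the jump at $Ly$ changes the ratio defining $w$ by at most $C$ times the probability of an arm from the jump to distance $Ld(y)/4$. By Lemma \ref{lem:arms}, this probability is $O(1/(Ld(y)))$. If $r_0/L\le|x-y|\le d(y)$, it is $O(|x-y|/(Ld(y)^2))$. This gives $(ii)$.

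In lattice units,
\begin{equation}\label{eq:dt}
\partial_t\av{\ph_A}^\xi=\sum_z\av{D_z;\ph_A}^\xi,\qquad\partial_t\log\frac{Z^\xi}{Z^+}=\sum_z\big(\av{D_z}^\xi-\av{D_z}^+\big).
\end{equation}
The terms are $O(|z|^{-2})$ at infinity, which justifies these formulas in infinite volume. Near the jumps we use Lemma \ref{lem:push}$(ii)$. In the second sum, each jump contributes a constant, up to the error in that lemma, and these constants cancel in $Y^\emptyset_t(0,x)$. So all three quantities are locally Lipschitz in the macroscopic variable $t$. With \eqref{eq:Z} and \eqref{eq:cont}, this gives compactness. The limit $\gamma$ does not depend on $t$, because $Y_t^\emptyset$ has period $1/L$.

By \eqref{eq:Z}, $(\log\gamma)''\asymp x^{-2}$ and $-(\log\gamma)'\asymp x^{-1}$. For $\eps\le s/2$, Proposition \ref{prop:pf} and \eqref{eq:Z} give
\[
\Big(\frac\eps s\Big)^2\asymp\frac{\gamma(2s)\gamma(s-\eps)-\gamma(s)\gamma(2s-\eps)}{\gamma(\eps)\gamma(s)}\asymp\frac{\eps\,\gamma(s)}{s\,\gamma(\eps)} .
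\]
Hence $\eps\gamma(\eps)\asymp s\gamma(s)$, which is $(i)$.

For $(iii)$, let $\rho=c\min(1,|y|)$, and assume $\rho\ge10s$, since otherwise the bound on $\Delta$ is trivial. The box $B_{\rho L}$ contains at most one jump. By Lemma \ref{lem:arms}, $\osc(\ph_0)_{\rho L}\le Cm(sL)\,s/\rho$. Up to this error we may replace $(\ph_0)_{\rho L}$ by its mean under any boundary that agrees with $\xi$ in the box. This gives the bound on $\Delta$, with $\psi(x)=\lim_{y\to\infty}w^{\{0\}}_s(x,y)$ the normalised magnetisation under a single jump at $x$. The same argument gives the bound on $\psi$ and the factorisation of $C_s(A)$. The bound $O(s^{-1/2})$ is Theorem \ref{thm:mix}$(iii)$.
\end{proof}

Extend $\gamma$ to an odd function. We identify kernels with operators on $L^2(\R)$, and put
\[
\sH(x,y):=\frac1{\pi(y-x)},\qquad G_t(x,y):=\frac{w^A_t(x,y)}{\pi(y-x)},\qquad K_t:=G_t-\sH .
\]
Write $\partial$ for differentiation and $|D|:=-\sH\partial$, which has symbol $|k|$. By Lemma \ref{lem:reg}$(ii)$,
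\begin{equation}\label{eq:K}
|K(x,y)|\le\frac C{d(x)+d(y)},\qquad|\partial_yK(x,y)|\le\frac C{d(y)\,(d(x)+d(y))} .
\end{equation}
So $K$ is antisymmetric, and $K\partial$ and $\partial K$ are Hilbert--Schmidt. By Hilbert's inequality, $\|K\|$ stays bounded as the boundary approaches $A$.

\begin{lem}[Riccati equation]\label{lem:ric}
One has $\gamma(x)=1/x$. There is a constant $\mathsf v>0$, independent of $A$, such that in time-integrated form
\[
\partial_tK=\mathsf v\,\big(-|D|K-K|D|+K\partial K\big),\qquad
\partial_t\log C_t(A)=\frac{\mathsf v}2\lim_{\eps\to0}\frac1\eps\int K_t(z,z+\eps)\,\mathrm dz .
\]
The limit is taken along a fixed sequence, after integration in $t$.
\end{lem}

\begin{proof}
Put $\Gamma(x,y)=\gamma(y-x)w^A(x,y)$ and, for fixed $x<y$,
\[
W^A(z)=\partial_z\Gamma(x,z)\,\Gamma(y,z)-\Gamma(x,z)\,\partial_z\Gamma(y,z).
\]
Let $W_\eps^A$ be the same expression with difference quotients of step $\eps$. By Proposition \ref{prop:pf},
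\begin{equation}\label{eq:flip}
\frac{\av{\cF_{Lz}\,\ph_A}^{x,y}}{\av{\ph_A}^+}\longrightarrow w(x,y)\,w(z,z+\eps)+\frac\eps{\gamma(\eps)}\frac{W_\eps^A(z)}{\gamma(y-x)},\qquad
\frac{\av{\cF_{Lz}\,\ph_A}^{+}}{\av{\ph_A}^+}\longrightarrow w(z,z+\eps).
\end{equation}
After further extractions, $\bar\kappa_\eps=\lim_LL^2\int_0^1\kappa_t\,\mathrm dt$ exists for a sequence $\eps\to0$, and the bounded sequence $\bar\kappa_\eps\eps/\gamma(\eps)$ has a limit $\kappa$.

In \eqref{eq:dt}, treat the terms within $\delta L$ of a jump by Lemma \ref{lem:push}$(ii)$. In the other terms replace $D_z$ by $\kappa_t\cF_z$, using Lemma \ref{lem:push}$(i)$. The tails are uniformly small by the bound $O(|z|^{-2})$. Integrate in $t$, let $L\to\infty$ using \eqref{eq:flip}, and then let $\eps\to0$. Write $\int_\delta$ for the integral over $|z-x|,|z-y|>\delta$. We obtain, locally uniformly in $x\ne y$,
\begin{align}
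\partial_t\log C_t(A)&=\lim_{\eps\to0}\bar\kappa_\eps\int\big(w(z,z+\eps)-1\big)\,\mathrm dz,\label{eq:e1}\\
\partial_t\Gamma(x,y)&=\kappa\int_\delta\big(W^A-w(x,y)W^\emptyset\big)+O(\delta^c),\label{eq:e2}\\
\kappa\int_\delta W^\emptyset&=\lambda_\delta\,\gamma(y-x)+O(\delta^c).\label{eq:e3}
\end{align}
The last equation expresses the periodicity of $Y_t^\emptyset(x,y)$ in $t$, and $\lambda_\delta$ does not depend on $x,y$.

For a single point, $C_t(\{a\})\to0$ as $t\to\infty$, while $0\le1-w(z,z+\eps)\le C\eps^2/d(z)^2$. So \eqref{eq:e1} forces $\kappa>0$.

To identify $\gamma$, let $\gamma_\delta=\gamma\mathbf 1_{|\cdot|>\delta}$ and $r=y-x$. Integration by parts gives
\[
\int_\delta W^\emptyset=-2(\gamma_\delta*\gamma_\delta)'(r)+2\gamma(\delta)\big(\gamma(r+\delta)+\gamma(r-\delta)\big).
\]
Since $\gamma(\delta)=O(1/\delta)$, the last term is $4\gamma(\delta)\gamma(r)+o(1)$ as a distribution on $r\ne0$. By \eqref{eq:e3}, $(\gamma*\gamma)'$ is thus a multiple of $\gamma$ away from $0$.

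Let $\hat\gamma(k)=\int_0^\infty\sin(kx)\gamma(x)\,\mathrm dx$. As $\gamma$ is decreasing and comparable to $1/x$, grouping consecutive half-periods shows that $\hat\gamma(k)\asymp1$ for $k>0$. For some $\lambda$, the function $k\hat\gamma(k)^2-\lambda\hat\gamma(k)$ is a polynomial. It is odd and grows at most linearly, so it is a multiple of $k$. Letting $k\downarrow0$ gives $\lambda=0$. Hence $\hat\gamma$ is constant on $k>0$, and $\gamma(x)=1/x$ because $\gamma(1)=1$.

Now $\Gamma=\pi(\sH+K)$. Expand \eqref{eq:e2}, and integrate by parts the terms containing $\partial_z\sH$. After division by $\pi^2$, the boundary terms and the term $(1-w)\int_\delta W^\emptyset$ add up, to within $o(1)$, to
\[
\frac1{\pi\delta}\big(K(x+\delta,y)+K(x-\delta,y)+K(x,y+\delta)+K(x,y-\delta)-4K(x,y)\big).
\]
This tends to $0$ as a distribution. The remaining terms tend to $2(\sH\partial K+K\partial\sH+K\partial K)$. We get the first equation off the diagonal, with $\mathsf v=2\pi\kappa$. Both sides are locally square integrable, so it holds everywhere. The second equation is \eqref{eq:e1}.
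\end{proof}

We now stretch the vertical coordinate by $\mathsf v$, so that $\mathsf v=1$. The bounds of Lemma \ref{lem:reg} are unaffected. Let $s<t$ be heights above $A$, and set
\[
\tau=t-s,\qquad E=e^{-\tau|D|},\qquad Q=\int_0^\tau e^{-2r|D|}\partial\,\mathrm dr=\tfrac12\sH(1-E^2).
\]
Then $\|Q\|\le\frac12$, and $Q$ has kernel $\frac12\sH(x,y)\,4\tau^2/((x-y)^2+4\tau^2)$. Write $(K,Q):=\iint K(x,y)Q(x,y)\,\mathrm dx\,\mathrm dy$, and $\det_2$ for the regularised determinant of a Hilbert--Schmidt perturbation of the identity.

\begin{lem}\label{lem:solve}
The operator $1-K_sQ$ is invertible, and
\[
K_t=E(1-K_sQ)^{-1}K_sE,\qquad\Big(\frac{C_t(A)}{C_s(A)}\Big)^2={\det}_2(1-K_sQ)\,e^{(K_s,Q)} .
\]
\end{lem}

\begin{proof}
As long as $1-K_sQ$ is invertible, the stated expression solves the Riccati equation. Solutions with $K\partial$ and $\partial K$ bounded are unique, by Duhamel's formula and Gr\"onwall's inequality.

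Write $K_t=EK_sE+N$. Then $N\partial=E((1-K_sQ)^{-1}-1)K_s\partial E$ is trace class. Averaging over $[0,\eps]$ converges strongly to the identity, so
\[
\frac1\eps\int N(z,z+\eps)\,\mathrm dz\longrightarrow-\Tr(N\partial)=\partial_\tau\log{\det}_2(1-K_sQ).
\]
The function $k(r)=\int K_s(z,z+r)\,\mathrm dz$ is odd, bounded and Lipschitz. The corresponding function for $EK_sE$ is $E^2k$. This term contributes $(E^2k)'(0)=\partial_\tau(K_s,Q)$, and the second formula follows. Since $C_t(A)$ is continuous and positive, the determinant never reaches $0$. So invertibility persists.
\end{proof}

\subsection{Crossing a spin}

Let $A=\{a_1,\dots,a_n\}$ lie below height $t$, and let $a_j^*$ be the reflection of $a_j$ in the line $\operatorname{Im}z=t$. Put
\[
\Pi(z):=\prod_{j=1}^n\big((z-a_j)(z-a_j^*)\big)^{-1/2},
\]
taken positive on this line. A \emph{spinor} for $(A,t)$ is a two-valued function $F=O(1/|z|)$ such that $F/\Pi$ is holomorphic in $\{\operatorname{Im}z<t\}$ and continuous up to the boundary. Spinors form a real vector space, and each is single-valued above $A$. For heights $s\le t$ above $A$, write $F(\cdot+is)=p_s+iq_s$ and
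\[
\cR_s(F):=q_s-G_sp_s\in L^2(\R).
\]
With $r=q-\sH p$, the Cauchy--Riemann equations give $r_t=Er_s$ and $Ep_t=p_s-Qr_s$. Since $\cR=r-Kp$, Lemma \ref{lem:solve} yields
\begin{equation}\label{eq:R}
\cR_t(F)=E(1-K_sQ)^{-1}\cR_s(F).
\end{equation}

\begin{lem}\label{lem:cross}
Let $A=A'\cup\{0\}$, with $A'$ strictly below the real axis. Let $F$ be a spinor for $(A,t)$ which is bounded near $0$, so that it restricts to a spinor for $(A',0)$. If $\cR_0^{A'}(F)=0$, then $\cR_t^A(F)=0$.
\end{lem}

\begin{proof}
We bound the two factors in \eqref{eq:R} as $s\downarrow0$. Put $\ell=\log(1/s)$.

\emph{The inverse.} Let
\[
X=\iint_{|y|\le2}\frac{1-w_s^A(x,y)}{\pi^2(x-y)^2}\,\mathrm dx\,\mathrm dy .
\]
By Lemma \ref{lem:reg}, $w_s^A(x,y)\le0$ when $x,y$ have opposite signs and $Cs\le|x|,|y|\le c$. So $X\ge c\ell$. The formula for the kernel of $Q$ gives $(K_s,Q)\le-X/2+C$.

Split $K_s$ with a smooth cutoff in $y$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Since $(1-w)^2\le2(1-w)$, the inner part has Hilbert--Schmidt norm at most $\sqrt{2X}$. The outer part $K^{\rm out}$ satisfies $\|K^{\rm out}Q\|_{\rm HS}\le\tau\|K^{\rm out}\partial\|_{\rm HS}\le C$, by \eqref{eq:K}. Thus $\|K_sQ\|_{\rm HS}\le\sqrt{X/2}+C$.

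Carleman's inequality \cite[XI.6]{DS} states that
\[
\|(1-B)^{-1}\|\,|{\det}_2(1-B)|\le\exp\big(\tfrac12+\tfrac12\|B\|_{\rm HS}^2\big).
\]
With Lemma \ref{lem:solve} and Lemma \ref{lem:reg}$(iii)$, we get
\begin{equation}\label{eq:inv}
\|(1-K_sQ)^{-1}\|\le C\Big(\frac{C_s(A)}{C_t(A)}\Big)^2\exp\Big(-\frac X4+C\sqrt X\Big)\le Cs^{-1+c}.
\end{equation}

\emph{The initial error.} Let $p_0+iq_0$ be the boundary value of $F$ on the real axis from below, so that $q_0=G_0^{A'}p_0$. With a suitable choice of branch, the boundary value from above is $\sgn(x)(p_0+iq_0)$. Near $0$ we have $F=O(|z|^{1/2})$ and $F'=O(|z|^{-1/2})$. At infinity near the axis, both are $O(1/|z|)$. Consequently
\[
\|F(\cdot+is)-\sgn\cdot(p_0+iq_0)\|_2+\|(\psi-\sgn)\,q_0\|_2\le Cs\sqrt\ell .
\]
Also $\|G_s^A\|\le C$, and $\|G_s^{A'}-G_0^{A'}\|\le Cs$ by Lemma \ref{lem:ric}. Up to an error $O(s\sqrt\ell)$ in $L^2$, we find
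\[
\cR_s^A(F)(x)=-\frac1\pi\,\mathrm{p.v.}\!\int\frac{\Delta(x,y)\sgn(y)\,p_0(y)}{y-x}\,\mathrm dy .
\]
By Lemma \ref{lem:reg}, the numerator is continuous in $y$, and its $y$-derivative is $O(|y|^{-1/2}(1+|y|)^{-1/2})$. It is bounded by
\[
k(y):=Cs\,(s+|y|)^{-1/2}(1+|y|)^{-1/2}.
\]
The range $|y-x|\le s$ therefore contributes $O(k(x))$. By Young's inequality, the ranges $s<|y-x|\le1$ and $|y-x|>1$ contribute at most $C\ell\|k\|_2$ and $C\|k\|_{4/3}$ in $L^2$. Hence $\|\cR_s^A(F)\|_2\le Cs\,\ell^{3/2}$.

By \eqref{eq:R} and \eqref{eq:inv}, $\|\cR_t^A(F)\|_2\le Cs^c\ell^{3/2}$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Remark \ref{rem:ising}, the preceding lemmas apply to both models along a common subsequence. Stretch the vertical coordinate of each by its own speed, and let $\alpha=\mathsf v/\tilde{\mathsf v}$. By continuity, we may assume that the points of $A$ have distinct heights. We prove the following by induction on $n=|A|$, for all $t$ above $A$:
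\begin{enumerate}
\item[$(a)$] $G_t^A=\tilde G_t^A$;
\item[$(b)$] $\cR_t^A$ vanishes on bounded spinors;
\item[$(c)$] $\cR^A_t$ has rank at most $n$.
\end{enumerate}
For $n=0$, we have $G=\sH$ and $q=\sH p$.

Let $n\ge1$. Translate the highest point to $0$, and write $A=A'\cup\{0\}$. Let $\mathcal S$ be the space of spinors for $(A,t)$, and let $\mathcal S_0$ be the subspace satisfying the assumptions of Lemma \ref{lem:cross}. Boundedness at $0$ is one complex linear condition. By induction, $\mathcal S_0$ is the same for both models, contains the bounded spinors, and has codimension at most $2+(n-1)$. By Lemma \ref{lem:cross}, both $\cR_t$ and $\tilde\cR_t$ vanish on $\mathcal S_0$. This gives $(b)$.

The range of $F\mapsto p_t$ contains every $p\in C_c^\infty(\R)$: multiply $\Pi$ by the Cauchy integral with real part $p/\Pi$. Its kernel contains the $n$-dimensional space $\mathcal N$ of spinors $i\Pi(z)P(z-it)$, where $P$ is a real polynomial of degree less than $n$. If $F\in\mathcal S_0$ and $p_t=0$, then $q_t=0$ and $F=0$. So $\mathcal S_0\cap\mathcal N=\{0\}$, and $\mathcal S_0\oplus\mathcal N$ has codimension at most $1$ in $\mathcal S$.

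It follows that $G_t-\tilde G_t$ vanishes on a closed subspace of $L^2$ of codimension at most $1$. An antisymmetric operator of rank at most $1$ is zero, which gives $(a)$.

Let $F^\circ$ be a bounded spinor and $F$ any spinor. The product $FF^\circ$ is holomorphic and $O(|z|^{-2})$. By $(b)$ and the antisymmetry of $G_t$,
\[
0=\operatorname{Im}\int FF^\circ=\int\big(q_tp_t^\circ+p_t\,G_tp_t^\circ\big)=\int\cR_t(F)\,p_t^\circ .
\]
The bounded spinors have codimension at most $2n$ and meet $\mathcal N$ trivially. So their real parts have closure of codimension at most $n$ in $L^2$. This gives $(c)$ and completes the induction.

By $(a)$ and Lemma \ref{lem:solve}, the ratios $C_t(A)/C_s(A)$ agree in the two models. For one point, $C_t(\{a\})$ depends only on the depth of $a$, so $C_t(\{a\})=\lambda\tilde C_t(\{a\})$ for a constant $\lambda>0$. Letting $s\downarrow0$ in Lemma \ref{lem:reg}$(iii)$ now gives $C_t(A)=\lambda^n\tilde C_t(A)$ by induction.
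\end{proof}

It remains to deduce the two corollaries.

\begin{proof}[Proof of Corollary \ref{cor:eta}]
By Theorem \ref{thm:main}, $\av{\ph_0\ph_{La}}/\av{\ph_0\ph_L}\to|a|^{-1/4}$ locally uniformly in $a\ne0$. So the two-point function is asymptotically isotropic and regularly varying with index $-1/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:field}]
Regular variation gives $\av{\ph_0\ph_x}\le C(L/(1+|x|))^{1/2}\av{\ph_0\ph_L}$ for $|x|\le CL$. The Gaussian bound then provides an integrable majorant for each normalised correlation function. So all moments converge to the integrals of $I$, which are the moments of the Ising field. These moments obey the Gaussian bound, and therefore determine the law.
\end{proof}

\begin{thebibliography}{ADTW19}
\small
\bibitem[ADC21]{ADC} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi_4^4$ models. \emph{Ann. of Math.}, \textbf{194}, 2021.
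\bibitem[ADTW19]{ADTW} M.~Aizenman, H.~Duminil-Copin, V.~Tassion, and S.~Warzel. Emergent planarity in two-dimensional Ising models with finite-range interactions. \emph{Invent. Math.}, \textbf{216}, 2019.
\bibitem[BB91]{BB} R.F.~Bass and K.~Burdzy. A boundary Harnack principle in twisted H\"older domains. \emph{Ann. of Math.}, \textbf{134}, 1991.
\bibitem[BFS82]{BFS} D.~Brydges, J.~Fr\"ohlich, and T.~Spencer. The random walk representation of classical spin systems and correlation inequalities. \emph{Comm. Math. Phys.}, \textbf{83}, 1982.
\bibitem[Bir57]{Bir} G.~Birkhoff. Extensions of Jentzsch's theorem. \emph{Trans. Amer. Math. Soc.}, \textbf{85}, 1957.
\bibitem[Car84]{Car} J.L.~Cardy. Conformal invariance and surface critical behavior. \emph{Nuclear Phys. B}, \textbf{240}, 1984.
\bibitem[CGN15]{CGN} F.~Camia, C.~Garban, and C.M.~Newman. Planar Ising magnetization field I. Uniqueness of the critical scaling limit. \emph{Ann. Probab.}, \textbf{43}, 2015.
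\bibitem[CHI15]{CHI} D.~Chelkak, C.~Hongler, and K.~Izyurov. Conformal invariance of spin correlations in the planar Ising model. \emph{Ann. of Math.}, \textbf{181}, 2015.
\bibitem[CI13]{CI} D.~Chelkak and K.~Izyurov. Holomorphic spinor observables in the critical Ising model. \emph{Comm. Math. Phys.}, \textbf{322}, 2013.
\bibitem[CIM23]{CIM} D.~Chelkak, K.~Izyurov, and R.~Mahfouf. Universality of spin correlations in the Ising model on isoradial graphs. \emph{Ann. Probab.}, \textbf{51}, 2023.
\bibitem[DS63]{DS} N.~Dunford and J.T.~Schwartz. \emph{Linear Operators, Part II}. Interscience, 1963.
\bibitem[DSS23]{DSS} J.~Ding, J.~Song, and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields}, \textbf{186}, 2023.
\bibitem[Dub11]{Dub} J.~Dub\'edat. Exact bosonization of the Ising model. \emph{arXiv:1112.4399}, 2011.
\bibitem[FFS92]{FFS} R.~Fern\'andez, J.~Fr\"ohlich, and A.D.~Sokal. \emph{Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory}. Springer, 1992.
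\bibitem[GGM12]{GGM} A.~Giuliani, R.L.~Greenblatt, and V.~Mastropietro. The scaling limit of the energy correlations in non-integrable Ising models. \emph{J. Math. Phys.}, \textbf{53}, 2012.
\bibitem[GJ09]{GJ} G.~Grimmett and S.~Janson. Random even graphs. \emph{Electron. J. Combin.}, \textbf{16}, 2009.
\bibitem[GPPS22]{GPPS22} T.S.~Gunaratnam, C.~Panagiotis, R.~Panis, and F.~Severo. Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition. \emph{arXiv:2211.00319}, 2022.
\bibitem[GPPS25]{GPPS25} T.S.~Gunaratnam, C.~Panagiotis, R.~Panis, and F.~Severo. The supercritical phase of the $\varphi^4$ model is well behaved. \emph{arXiv:2501.05353}, 2025.
\bibitem[KPP23]{KPP} D.~Krachun, C.~Panagiotis, and R.~Panis. Scaling limit of the cluster size distribution for the random current measure on the complete graph. \emph{arXiv:2310.02087}, 2023.
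\bibitem[KST23]{KST} L.~K\"ohler-Schindler and V.~Tassion. Crossing probabilities for planar percolation. \emph{Duke Math. J.}, \textbf{172}, 2023.
\bibitem[Leb74]{Leb} J.L.~Lebowitz. GHS and other inequalities. \emph{Comm. Math. Phys.}, \textbf{35}, 1974.
\bibitem[LO24]{LO} P.~Lammers and S.~Ott. Delocalisation and absolute-value-FKG in the solid-on-solid model. \emph{Probab. Theory Related Fields}, \textbf{188}, 2024.
\bibitem[LW16]{LW} T.~Lupu and W.~Werner. A note on Ising random currents, Ising-FK, loop-soups and the Gaussian free field. \emph{Electron. Commun. Probab.}, \textbf{21}, 2016.
\bibitem[Ope26]{OAI} OpenAI. Conformal universality of bulk Ising correlations under weak interactions. Preprint, github.com/openai/math, 2026.
\bibitem[Pal07]{Pal} J.~Palmer. \emph{Planar Ising Correlations}. Birkh\"auser, 2007.
\bibitem[SG73]{SG} B.~Simon and R.B.~Griffiths. The $(\varphi^4)_2$ field theory as a classical Ising model. \emph{Comm. Math. Phys.}, \textbf{33}, 1973.
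\bibitem[She05]{She} S.~Sheffield. Random surfaces. \emph{Ast\'erisque}, \textbf{304}, 2005.
\end{thebibliography}

\appendix
\section{Crossing estimates and mixing for $\ph^4$}\label{app}

We prove Theorem \ref{thm:mix}, using only the material that precedes it.

Let $\mathcal C(m,n)$ be the event that $[-m,m]\times[-n,n]$ is crossed horizontally. K\"ohler-Schindler and Tassion \cite[Theorem 1]{KST} proved the following. For every $k\ge1$ there is an increasing homeomorphism $\psi_k$ of $[0,1]$ such that
\[
P[\mathcal C(kn,n)]\ge\psi_k\big(P[\mathcal C(n,kn)]\big)
\]
for all $n$ and every positively associated bond percolation $P$ invariant under the symmetries of $\Z^2$. The next lemma lets us apply this, for open or dual paths, in free boxes.

\begin{lem}\label{lem:inv}
For every $R$ there is an invariant positively associated percolation which dominates $\Psi^0_{B_R}$ and whose restriction to $B_R$ is dominated by $\Psi^0_{B_{3R}}$.
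\end{lem}

\begin{proof}
First discretise the moduli. Their law, and the law of the edges given the moduli, are stationary for attractive birth and death dynamics which are monotone in the box. Run these dynamics from time $-\infty$ in all boxes, with common Poisson clocks, using separate clocks for births and for deaths. Take the union of the edge configurations of the boxes $B_R(x)$, $x\in\Z^2$. It is invariant and satisfies both dominations. It increases with the birth clocks and decreases with the death clocks, so it is associated by Harris' inequality. These properties pass to a weak limit as the discretisation is removed.
\end{proof}

Consider a $3r\times r$ rectangle at the centre of $B_{3R}$, with $R/r$ fixed. Under $\Psi^0_{B_{3R}}$, its long crossing has probability at most $1-c$. Otherwise this probability would also be close to $1$ at some $\beta<\beta_c$. Since every conditional law dominates the free one, a Peierls argument would give percolation and a positive magnetisation there. By Lemma \ref{lem:inv} and the theorem above,
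\begin{equation}\label{eq:dual}
\text{dual crossings of any fixed shape have probability at least $c$ under $\Psi^0_{B_R}$.}
\end{equation}

An open circuit does not impose maximal boundary conditions, because its moduli may be small. However, given the edges and the other moduli, $|\ph_x|<\delta$ has probability at most $C\delta(1+\sum_{y\sim x}|\ph_y|)$. The bound \eqref{eq:mean} survives conditioning on any of the indicators $\mathbf 1[|\ph_y|\ge\delta]$. So we can fix $\delta\in(0,b)$ such that, under any free measure,
\begin{equation}\label{eq:ber}
\text{given $\omega$, the moduli dominate $\delta$ times independent Bernoulli$(p)$ variables.}
\end{equation}

\begin{lem}\label{lem:circ}
Let $\mathcal A\subset\Lambda$ be an annulus separating a site $o$ from a set $S$, at distance at least $r/100$ from $S$. For all $\zeta\ge0$ tame at scale $r$,
\[
\Psi^0_\Lambda\big[|\ph_o|\,;\,o\lr\mathcal A\big]\ge c\,\Psi^0_\Lambda[\mathcal A\text{ contains an open circuit}]\;\av{\ph_o\mid\ph|_S=\zeta}_\Lambda .
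\]
\end{lem}

\begin{proof}
Condition on the open circuit $\Gamma$ furthest from $o$. Let $F(\eta)$ be the magnetisation at $o$ when $\Gamma$ is pinned to $\eta$. By \eqref{eq:ber}, the conditional mean of $|\ph_o|\mathbf 1[o\lr\Gamma]$ is at least $\mathrm EF(\delta\epsilon)$. By GHS this is at least $(\delta/b)\,\mathrm EF(b\epsilon)$. Lemma \ref{lem:pin} concludes.
\end{proof}

\begin{lem}\label{lem:free}
Consider a rectangle of fixed shape at macroscopic distance from $\partial B_R$. Under $\Psi^0_{B_R}$, it has a long open crossing with probability at least $c$. Moreover, Theorem \ref{thm:mix}$(iii)$ holds.
\end{lem}

\begin{proof}
Put $K=100$ and $\chi(R)=\sum_y\av{\ph_0\ph_y}_{B_R}$. Call $r=K^n$ \emph{good} if
\[
\chi(Kr)\ge K^{1/2}\chi(r)\quad\text{and}\quad\chi(K^2r)\le K^3\chi(Kr).
\]
Since $cR\le\chi(R)\le CR^2$ by \eqref{eq:SL}, there are infinitely many good scales. Fix a large one, and set $\alpha=\chi(Kr)^{1/2}/r$.

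\emph{Crossings at a good scale.} Let $\Lambda=B_{2Kr}$. Let $Y$ be the sum of $(\sum_{x\in\mathcal C}|\ph_x|)^2$ over the clusters $\mathcal C$ of diameter larger than $r$. Exploring the clusters that leave $B_r(x)$ shows that the other clusters contribute at most $\chi(r)$ to $\sum_y\av{\ph_x\ph_y}_\Lambda$. With the Gaussian bound, this gives
\[
\Psi^0_\Lambda[Y]\ge|B_{Kr}|\chi(Kr)-|\Lambda|\chi(r)\ge c\,r^4\alpha^2,\qquad
\Psi^0_\Lambda[Y^2]\le\Big\langle\Big(\sum_x\ph_x\Big)^4\Big\rangle_\Lambda\le Cr^8\alpha^4 .
\]
So $Y\ge cr^4\alpha^2$ with probability at least $c$. Now use Lemma \ref{lem:inv} and monotonicity in the domain. In any free domain, at distance at least $10Kr$ from its boundary, crossings and circuits of fixed shape at scale $r$ have probability at least $c$. At the same distance from the boundary,
\begin{equation}\label{eq:arm}
\Psi^0\big[|\ph_y|\,;\,y\lr\partial B_{r/2}(y)\big]\ge c\alpha .
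\end{equation}
By Lemma \ref{lem:pin}, this implies $\alpha\le Cm(r/4)$. Conversely, Lemma \ref{lem:circ} and gluing with circuits give $\av{\ph_0\ph_y}_{B_{K^2r}}\ge c\,m(r)^2$ for $|y|\le r$. Hence
\begin{equation}\label{eq:alpha}
c\,m(r)\le\alpha\le Cm(r/4).
\end{equation}

\emph{Growth above a good scale.} We claim that, for $Kr\le R\le r^{3/2}$,
\begin{equation}\label{eq:growth}
c\,\frac Rr\le\frac{\chi(R)}{\chi(Kr)}\le C\Big(\frac Rr\Big)^2 .
\end{equation}
For the upper bound, condition on the spins outside $B_{2r}(0)\cup B_{2r}(y)$. By \eqref{eq:DSS} and \eqref{eq:m}, $\av{\ph_0\ph_y}_{B_R}\le\av{\ph_0\ph_y}_{B_{Kr}}+Cm(r)^2$, where the first term is $0$ if $y\notin B_{Kr}$. Sum over $y$ and use \eqref{eq:alpha}.

For the lower bound we may assume $R\ge K^2r$. Tile the plane by blocks of side $r/16$. For a block $B$, let $q(B)$ be the magnetisation at $0$ in $B_R$ when $B$ is pinned to $r^{1/3}$. Let $R'\in[R/4,R/2]$. If $B$ meets $\partial B_{R'}$ and $y\in B$, then Lemma \ref{lem:circ}, \eqref{eq:arm} and a circuit around $y$ give
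\begin{equation}\label{eq:q}
\av{\ph_0\ph_y}_{B_R}\ge c\,\alpha\,q(B).
\end{equation}

Consider now the model in $B_{r^2}$ with boundary pinned to $b$. Let $F$ be the conditional mean of $\ph_0$ given the spins on $\partial B_{R'}$. Flipping the cluster of the pinned boundary changes the sign of the expectation of $F$. By FKG and \eqref{eq:DSS}, changing tame values in one block $B$ changes $F$ by at most $2q(B)$. So, up to a negligible error,
\[
\av{\ph_0}\le\sum_{B\cap\partial B_{R'}\neq\emptyset}q(B)\,\Psi[B\lr\partial B_{r^2}]\le\frac C\alpha\sum_{B\cap\partial B_{R'}\neq\emptyset}q(B)\,\av{\ph_{y(B)}},
\]
where $y(B)$ is the centre of $B$. The second step again uses \eqref{eq:arm} and a circuit. The translated inequality holds around every site at distance more than $R$ from $\partial B_{r^2}$.

If $\frac C\alpha\sum_Bq(B)\le\frac12$, then $c\sqrt r$ iterations would make $m(r^2)$ negligible. This contradicts $m(r^2)\ge cr^{-2}$. Hence $\sum_Bq(B)\ge c\alpha$ for every $R'$. Summing \eqref{eq:q} over $y$, $B$ and $cR/r$ well separated values of $R'$ gives $\chi(R)\ge c\,Rr\alpha^2$. This proves \eqref{eq:growth}.

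\emph{All scales.} Consider the increments of $k\mapsto\log_K\chi(K^k)$ beyond the good index $n$. By the lower bound in \eqref{eq:growth}, an increment of size at least $\frac12$ occurs within a bounded distance. By the upper bound, the run of increments larger than $3$ that follows it has bounded length. The end of this run is another good scale. So consecutive good scales have bounded ratios.

Crossings at any scale now follow by gluing crossings at a comparable smaller good scale. Finally, let $r'\le r^{4/3}$ be a good scale above $r$, with constant $\alpha'$. Then \eqref{eq:growth} gives $r'\alpha'^2\ge c\,r\alpha^2$. With \eqref{eq:alpha} and the monotonicity of $m$, this yields Theorem \ref{thm:mix}$(iii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix}$(i)$ and $(ii)$]
Pin $\partial B_r$ and $\partial B_{10r}$ to $r^{1/3}$ times two separate ghosts. Let $f(r)$ be the correlation of these ghosts, which is the probability that they are connected. We first show that $f(r)\le1-c$.

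Work under $\Psi^0_{B_{10r}}$. By \eqref{eq:dual}, there is a dual circuit in $B_{6r}\setminus B_{5r}$ with probability at least $c$. Conditionally on this annulus, Lemma \ref{lem:free} provides open circuits in $B_{3r}\setminus B_{2r}$ and in $B_{9r}\setminus B_{8r}$ with probability at least $c$. So for some values $\Gamma,\Gamma'$ of the innermost and outermost such circuits, the conditional probability that they are connected is at most $1-c$.

Pin $\Gamma$ and $\Gamma'$ to $\lambda\epsilon$ and $\lambda'\epsilon$ times two ghosts. Let $F(\lambda,\lambda')$ be the correlation of these ghosts, averaged over the Bernoulli$(p)$ variables $\epsilon$. By \eqref{eq:ber}, $F(\delta,\delta)\le1-c$. Applying Lemma \ref{lem:pin} to each circuit in turn gives $F(b,b)\ge f(r)$. Moreover, $F$ is increasing and at most $1$.

By the Lee--Yang theorem, $F$ extends in each variable to a holomorphic function on the right half-plane with non-negative real part. Indeed, before averaging, a field $h$ on the other ghost multiplies the partition function by $\cosh h+F\sinh h$, which cannot vanish for $\operatorname{Re}h>0$. Such functions form a normal family.

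Suppose that $f(r)\to1$ along a sequence. Then $F(\lambda,b)\to1$ for all $\lambda\ge b$, and hence for $\lambda=\delta$ by Vitali's theorem. Repeating this in the second variable gives $F(\delta,\delta)\to1$, a contradiction.

By monotonicity, in any model without field, an annulus of aspect ratio $10$ thus contains a dual circuit with probability at least $c$, conditionally on tame values outside it. Apply this to the annuli between the radii $\sqrt{rR}$ and $R$. For $R\ge Cr$, two ghosts multiplying the value $M=r^{1/3}$ on $S$ and on $S'$ then have correlation at most $C(r/R)^c$.

Now allow arbitrary fields. The effective coupling of the two ghosts is
\[
J=\frac14\log\frac{Z(M,M)Z(-M,-M)}{Z(M,-M)Z(-M,M)} .
\]
Add fields on the ghosts which cancel their effective fields. Their covariance becomes $\tanh J$, so $J\le C(r/R)^c$ by \eqref{eq:DSS}. By FKG, $\partial_{\eta_x}\partial_{\zeta_y}\log Z\ge0$. The quantity in $(i)$ is therefore at most $8J$ for all tame values.

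If $\eps r\le R\le Cr$, cover $S$ by a bounded number of boxes of radius a small multiple of $\eps r$. Change $\eta$ in one box at a time, treating the other pinned sites as fields. This proves $(i)$.

Finally, $(ii)$ follows from $(i)$, Lemma \ref{lem:free} and \eqref{eq:dual}.
\end{proof}

\end{document}
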